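\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

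\begin{document}

\title[Semisimplicity of Iwasawa modules]{Semisimplicity of Iwasawa modules for almost all cyclic fields of degree $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that for almost all Dirichlet characters $\psi$ of order $p$, the Iwasawa power series of $L_p(s,\psi)$ has only simple zeros, and $L_p(s,\psi)$ does not vanish on $\Z_p$. For regular $p$ we prove the semisimplicity conjecture, and Schneider's extension of Leopoldt's conjecture to all Tate twists, for $F(\mu_p)$ and almost all cyclic fields $F$ of degree $p$.
\end{abstract}

\maketitle

\section{Introduction}

Weil proved that Frobenius acts semisimply on the Tate module of the Jacobian of a curve over $\F_q$, with eigenvalues of absolute value $\sqrt q$. In particular no eigenvalue is an integral power of $q$. For a number field $E$ containing $\mu_p$, Iwasawa's substitute for the Tate module is $\X_\infty\otimes\Q_p$, where $\X_\infty$ is the Galois group of the maximal unramified abelian $p$-extension of $E(\mu_{p^\infty})$. Frobenius is replaced by a generator $\gamma_E$ of $\Gal(E(\mu_{p^\infty})/E)$, and $q$ by the value $\chi(\gamma_E)$ of the cyclotomic character. The two properties then become the following conjectures (see \cite{CL}, \cite{Greenberg}, \cite{Schneider}).

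\begin{conj}\label{ss} (Semisimplicity)
The action of $\gamma_E$ on $\X_\infty\otimes\Q_p$ is semisimple.
\end{conj}

\begin{conj}\label{sch} (Schneider)
Let $G_{E,p}$ be the Galois group of the maximal extension of $E$ unramified outside $p$. Then $H^2(G_{E,p},\Q_p/\Z_p(m))=0$ for every integer $m\ne1$.
\end{conj}

The second statement holds for a given $m\neq 1$ if $\chi(\gamma_E)^{1-m}$ is not an eigenvalue of $\gamma_E$ \cite{Schneider}. The case $m=0$ is Leopoldt's conjecture. Khare and Wintenberger \cite{KW} showed that, for totally real fields, Leopoldt's conjecture is itself a semisimplicity statement, about Iwasawa modules ramified at auxiliary primes. Their accompanying reciprocity conjecture was proved by Sharifi \cite{Sharifi}.

Proofs of the conjectures of Leopoldt and Gross--Kuz'min have recently been announced \cite{OpenAI}. These concern the eigenvalues $\chi(\gamma_E)$ and $1$, which are governed by $p$-adic logarithms of algebraic numbers, as in Greenberg's work on abelian fields \cite{Greenberg}. No such description is known for a general eigenvalue. There are criteria for semisimplicity \cite{JS}, and it can fail for non-cyclotomic $\Z_p$-extensions \cite{Kisilevsky}. Random matrix models \cite{EJV}, \cite{KSV} suggest that exceptions should have density zero. We know of no earlier proof of either conjecture for almost all members of a family in which the typical dimension of $\X_\infty\otimes\Q_p$ tends to infinity.

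In this paper we give one. ``Almost all'' refers to natural density, with fields and characters ordered by conductor.

\begin{theorem}\label{fields}
Let $p$ be an odd regular prime. For almost all cyclic extensions $F/\Q$ of degree $p$, and $E=F(\mu_p)$, the action of $\gamma_E$ on $\X_\infty\otimes\Q_p$ is semisimple and has no eigenvalue in $\Q_p$. Thus Conjectures \ref{ss} and \ref{sch} hold for $E$.
\end{theorem}

We deduce this from a theorem on $p$-adic $L$-functions, whose principal case holds for every odd $p$. Let $\theta$ be an even power of the Teichm\"uller character $\omega$, and $\psi$ a Dirichlet character of order $p$ that is \emph{tame}, i.e., of conductor prime to $p$. Write $L_p(1-s,\theta\psi)$ as a power series in $T=(1+p)^s-1$, and let $f_{\theta\psi}(T)$ be the distinguished polynomial of this series.

\begin{theorem}\label{main}
Let $p$ be an odd prime, and assume that $\theta=1$ or that $p$ is regular. For almost all tame $\psi$ of order $p$, every root $\kappa$ of $f_{\theta\psi}$ is simple and satisfies $1+\kappa\notin\mu_p\cdot(1+p\Z_p)$.
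\end{theorem}

Among characters of conductor at most $X$, almost all have $\deg f_{\theta\psi}\gg\log\log X$. The proofs are unconditional and do not use \cite{OpenAI}. They do not settle either conjecture for every field, and we do not treat $p=2$, or $\theta\ne1$ for irregular $p$.

The proof exploits ramification at auxiliary primes. In \S\ref{fox} we write $f_{\theta\psi}$ as a determinant indexed by the primes ramified in $\psi$, using Fox calculus as in \cite{Morishita} and \cite{Mizusawa}. In \S\ref{equi} we show that suitable $p$-adic digits of this matrix behave randomly. Here we use Smith's idea of comparing the vertices of a cube of characters through a Frobenius element in a governing field \cite{Smith}, which was adapted to degree $p$ in \cite{KP}.

The main new difficulty is that the roots are not known in advance, and that their number, residue degrees and ramification indices are unbounded. In \S\S\ref{random}--\ref{roots} we show that a multiple root nevertheless imposes one of a short list of linear conditions on a long run of digits. In \S\ref{proofs} we show that these conditions almost never hold.

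\subsection{\it Notation}
Implied constants and constants $C$ depend only on $p$. We fix embeddings of $\overline\Q$ in $\mathbb C$ and $\overline\Q_p$, and a primitive $p$th root of unity $\zeta$. Put
$$k=\Q(\zeta),\quad K=\Q_p(\zeta),\quad \Oc=\Z_p[\zeta],\quad \pi=\zeta-1,\quad \Lambda=\Oc[[T]],\quad \fm=(\pi,T).$$
The valuation $v$ on $\overline K$ is normalised by $v(\pi)=1$. The valuation of a vector or matrix is the least valuation of an entry, and a vector is \emph{primitive} if its valuation is $0$. We let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $\Q$, with generator $\gamma$ corresponding to $1+p$.

We fix $\theta$ as in Theorem \ref{main}. Let $k_\theta\subset k$ be its field and $\Delta=\Gal(k_\theta/\Q)$. We use the hypothesis on $\theta$ only through a standard consequence: the maximal pro-$p$ extension of $k_\theta$ unramified outside $p$ is its cyclotomic $\Z_p$-extension.

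A \emph{marked prime} is a prime $\fl$ of $k$ whose norm is a rational prime $\ell\equiv1\bmod p$. The power residue symbol $\psi_\fl=(\cdot/\fl)$ is a Dirichlet character of order $p$ and conductor $\ell$. Every tame character of order $p$ is uniquely a product $\psi_{\fl_1}\cdots\psi_{\fl_t}$ in which the norms $\ell_1,\dots,\ell_t$ are distinct.

\section{Some Fox calculus}\label{fox}

\subsection{\it A presentation}
Let $\PP$ be a finite set of marked primes with distinct norms. Let $G$ be the Galois group of the maximal pro-$p$ extension of $k_\theta$ unramified outside $p$ and these norms. By Schur--Zassenhaus we may lift $\Delta$ and let it act on $G$.

For $\fl\in\PP$ choose a place above $\fl\cap k_\theta$. At this place choose a generator $\tau_\fl$ of inertia with $\psi_\fl(\tau_\fl)=\zeta$, and a Frobenius element $\sigma_\fl$ with $\psi_\fl(\sigma_\fl)=1$. As $p\nmid|\Delta|$, there is also a $\Delta$-invariant $\tau_0\in G$ that maps to $\gamma$ and is killed by all the $\psi_\fl$.

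Let $\fF$ be the free pro-$p$ group on symbols $x_0$ and $\delta x_\fl$ ($\delta\in\Delta$, $\fl\in\PP$). Map it equivariantly to $G$ by $x_0\mapsto\tau_0$ and $x_\fl\mapsto\tau_\fl$.

\begin{lemma}\label{koch}
This map is onto. If $s_\fl\in\fF$ lifts $\sigma_\fl$, the kernel is normally generated by the $\Delta$-conjugates of the elements $r_\fl=s_\fl x_\fl s_\fl^{-1}x_\fl^{-\ell}$.
\end{lemma}

\begin{proof}
The quotient of $G$ by its tame inertia groups $I_w$ is $\Gamma$, and $H^2(\Gamma,\F_p)=0$. The localisation sequence with $\F_p$-coefficients therefore gives an exact sequence $0\to H^1(\Gamma)\to H^1(G)\to\bigoplus_wH^1(I_w)\to0$ and an injection $H^2(G)\to\bigoplus_wH^2(k_{\theta,w})$ (see \cite[Ch.~X]{NSW}). The first shows that we have a minimal set of generators. The second shows that the local relations suffice \cite[Ch.~6, 11]{Koch}.
\end{proof}

Let $g\mapsto\bar g$ be the homomorphism $\fF\to\Z_p[[T,Z_\fl:\fl\in\PP]]^\times$ with $x_0\mapsto1+T$ and $\delta x_\fl\mapsto1+Z_\fl$. A \emph{derivation} is a continuous map from $\fF$ to this ring with $\partial(gh)=\partial g+\bar g\,\partial h$. Define derivations $\partial_0$ and $\partial_\fl$ by $\partial_0x_0=1$ and $\partial_\fl(\delta x_\fl)=\theta(\delta)$, each being zero on the other generators. If $\theta=1$ then
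\begin{equation}\label{fund}
\bar g-1=T\,\partial_0g+\sum_\fl Z_\fl\,\partial_\fl g .
\end{equation}

Now let $\psi=\psi_{\fl_1}\cdots\psi_{\fl_t}$ with all $\fl_a\in\PP$. We write subscripts $a$ in place of $\fl_a$. Specialise $Z_{\fl_1},\dots,Z_{\fl_t}$ to $\pi$ and the other $Z_\fl$ to $0$. Define a $t\times t$ matrix $A$ and a column $A_0$ over $\Lambda$ by
\begin{equation}\label{defA}
A_{ab}=\delta_{ab}(\bar s_a-1)-\pi\,\partial_bs_a,\qquad A_{a0}=-\pi\,\partial_0s_a .
\end{equation}
It will matter that the power series $\partial_{\fl'}s_\fl$ are independent of $\psi$; only their specialisation varies.

If $\theta=1$ we choose an index $b_0$, and let $\tilde A$ be $A$ with column $b_0$ replaced by $A_0$. By (\ref{fund}) the columns of $A$ sum to $-(T/\pi)A_0$. Hence
\begin{equation}\label{tilde}
\det A=-(T/\pi)\det\tilde A\qquad(\theta=1).
\end{equation}

\begin{prop}\label{det}
Up to a unit of $\Lambda[1/p]$, the polynomial $f_{\theta\psi}$ equals $\det A$ if $\theta\ne1$, and $\det\tilde A$ if $\theta=1$.
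\end{prop}

\begin{proof}
Let $F$ be the field of $\psi$ and $L_\infty$ the cyclotomic $\Z_p$-extension of $Fk_\theta$. Let $Y$, resp.\ $Y'$, be the Galois group of the maximal abelian $p$-extension of $L_\infty$ unramified outside $p$, resp.\ $p\ell_1\cdots\ell_t$. By the main conjecture \cite[Theorem 1.3]{Wiles}, $f_{\theta\psi}$ is the characteristic polynomial of $\gamma-1$ on the $\theta\psi$-part of $Y\otimes K$. The kernel of $Y'\to Y$ is generated by tame inertia groups. Each of these is centralised by an inertia group over $k_\theta$, which maps onto $\Gal(F/\Q)$. So we may replace $Y$ by $Y'$.

Delete from the presentation of Lemma \ref{koch} the generators belonging to the other primes of $\PP$. The resulting Fox matrix presents a module $\mathcal A$ in an exact sequence $0\to Y'\to\mathcal A\to I\to0$, where $I$ is the augmentation ideal of $\Gal(L_\infty/k_\theta)$ \cite[Ch.~V, \S6]{NSW}. After specialisation $\partial_br_a=A_{ab}$ and $\partial_0r_a=A_{a0}$, because $1+\zeta+\dots+\zeta^{\ell_a-1}=1$.

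Invert $p$ and take $\theta\psi$-parts. If $\theta\ne1$, both $I$ and the generator $dx_0$ of $\mathcal A$ disappear. If $\theta=1$, then $I$ becomes free on the image $\pi$ of $dx_{b_0}$, and we divide by that generator. In the two cases the $\theta\psi$-part of $Y'\otimes K$ is presented by $A$ and by $\tilde A$ respectively.
\end{proof}

\subsection{\it The R\'edei matrix}
The \emph{level} of the index $a$ is $j(a)=\ord_p(\ell_a-1)-1$. Put $d_a=p^{j(a)}$ and $\lambda=\sum_ad_a$. The image of $\sigma_a$ in $\Gamma$ is $\gamma^{c_ad_a}$ with $c_a\in\Z_p^\times$.

Define $e_{ab}\in\F_p$ by $\psi_b(\sigma_a)=\zeta^{e_{ab}}$, so that $e_{aa}=0$. The reduction of $\partial_b$ modulo $\fm$ is a character $\xi_b:G\to\F_p$, and we put $\xi_{ab}=\xi_b(\sigma_a)$. If $\theta=1$ then $\xi_{ab}=e_{ab}$. If $\theta\ne1$, then $\xi_b$ is the unique $\theta$-equivariant character that is unramified outside $p\ell_b$ and has $\xi_b(\tau_b)=1$. Thus $e_{ab}$ and $\xi_{ab}$ depend only on $\fl_a$ and $\fl_b$.

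The \emph{R\'edei matrix} of $\psi$ is $R_{ab}=\delta_{ab}\sum_ce_{ac}-\xi_{ab}$. We have
\begin{equation}\label{sbar}
\bar s_a=(1+T)^{c_ad_a}\,\zeta^{R_{aa}+\xi_{aa}} .
\end{equation}
Since $p\in\pi\fm$, this gives
\begin{equation}\label{firstorder}
A\equiv\diag\big(T^{d_a}u_a(T)\big)+\pi R\pmod{\pi\fm},\qquad u_a\in\Lambda^\times,\ u_a(0)=c_a .
\end{equation}
So $\det A$ is a unit times a distinguished polynomial of degree $\lambda$, and its roots have valuation at least $1/\lambda$.

\begin{lemma}\label{recip}
Fix $\fl_b$. As functions of $\fl_a$, the symbols $e_{ab}$ and $e_{ba}$, and also $\xi_{ab}$ and $\xi_{ba}$ if $\theta\ne1$, are the values at $\Frob_{\fl_a}$ of characters $\Gal(\overline\Q/k)\to\F_p$ unramified outside $p\ell_b$. Every non-trivial linear combination of these two or four characters is ramified above $\ell_b$.
\end{lemma}

\begin{proof}
For $e_{ab}$ and $\xi_{ab}$ the characters come from $\psi_b$ and $\xi_b$. For $e_{ba}$ it is the Kummer character of $\ell_b$.

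For $\xi_{ba}$, work in the ideles of $k_\theta$ modulo $p$th powers. Let $\varpi$ be the $\theta$-component of a uniformiser at $\fl_b$. The quotient by $k_\theta^\times$ and the units away from $p$ is $\Gamma/p$, which has no $\theta$-part. So $\varpi=yu$, with $y\in k_\theta^\times$ and $u$ a unit idele trivial at $p$, both in the $\theta$-part. Artin reciprocity gives $\xi_a(\varpi)=\xi_a(u)$. Only the places above $\ell_a$ contribute to $\xi_a(u)$. They contribute equally, and $u=y^{-1}$ there. Hence $\zeta^{\xi_{ba}}=(y/\fl_a)^{\pm|\Delta|}$, where $y$ does not depend on $a$. The valuation of $y$ is prime to $p$ at $\fl_b$ and divisible by $p$ away from $\ell_b$.

Each of the characters is ramified above $\ell_b$, and $\Gal(k/\Q)$ acts on them through the distinct characters $1,\omega,\theta,\omega\theta^{-1}$. The last assertion follows.
\end{proof}

\section{Elements of analytic number theory}\label{analytic}

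\subsection{\it Boxes}
We consider tame characters of conductor at most $X$, with $X$ large. Put
$$z=\log\log X,\qquad N=(\log z)^{1/3},\qquad \varepsilon=\exp(-\exp(z^{1/5})).$$
Let $J$ be least with $p^J\ge z/\sqrt N$, and let $q$ be the least power of $p$ exceeding $z^3$. A prime $\ell$ is \emph{tiny} if $\log\log\ell\le z^{1/4}$, and \emph{small} if $\log\log\ell\le3z^{1/4}$. Cut the non-tiny range into intervals whose endpoints have ratio between $1+1/\log X$ and $1+2/\log X$, with both thresholds among the endpoints.

A \emph{box} is a product $\PP_1\times\dots\times\PP_t$, viewed as a set of characters. Each factor is either one marked prime of tiny norm, or the set of all marked primes with norm in one interval and one class modulo $q$. The tiny norms and the intervals are required to be increasing, so that distinct boxes are disjoint. We call an index tiny or small if its primes are. A box is \emph{good} if all its conductors are at most $X$ and the following hold, with suitable fixed constants.

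\begin{itemize}
\item[(B1)] $t\ll z$, and $d_a\le z^2$ for all $a$. Hence $\lambda\le z^4$, and $j(a)$ and $c_a\bmod p$ are constant on the box.
\item[(B2)] For $j<J$ the number $t_j$ of indices of level $j$ is $\gg z/p^j$. At most $N$ indices have level $\ge J$.
\item[(B3)] There are $O(z^{1/4})$ small indices, and all of them have $d_a\le z^{1/3}$.
\end{itemize}

\begin{lemma}\label{boxes}
Good boxes contain all but a proportion $o(1)$ of the tame characters of order $p$ and conductor at most $X$.
\end{lemma}

\begin{proof}
The number $g(n)$ of tame characters of order dividing $p$ and conductor $n$ is multiplicative. Its Dirichlet series is $\zeta_k(s)$ times an Euler product converging for $\mathrm{Re}\,s>1/2$. So $\sum_{n\le X}g(n)\sim cX$ with $c>0$, and the conductor is divisible by $d$ with probability $O(g(d)/d)$.

Let $S$ be a set of primes up to $X$, let $M=\sum_{\ell\in S}g(\ell)/\ell$, and let $\nu$ be the number of primes of $S$ dividing the conductor. By the above, $\nu\ne0$ with probability $O(M)$. The bound of \cite{HR} for non-negative multiplicative functions shows that $y^\nu$ has mean $O(e^{(y-1)M})$ for $y=1/2$ and $y=2$. Hence $M/2\le\nu\le2M$ with probability $1-O(e^{-M/10})$. Conditions (B1)--(B3) now follow from the uniform estimate \cite{Pomerance}
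$$\sum_{\ell\le x,\ \ell\equiv1\ (Q)}\frac1\ell=\frac{\log\log x+O(\log Q)}{\varphi(Q)} .$$
Two prime factors lie in the same interval with probability $O(z/\log X)$. Finally, a box with $t\ll z$ that straddles $X$ has all its conductors greater than $X(1-O(z/\log X))$.
\end{proof}

We split each non-tiny factor of a good box into $p-1$ parts, each containing one marked prime of every norm that occurs. This divides the box into \emph{reduced boxes}. For a reduced box we apply \S\ref{fox} with $\PP$ the union of its factors. By the Siegel--Walfisz theorem, a non-tiny factor of a good or reduced box, with upper endpoint $H$, has at least $H/(\log X)^3$ elements. We write $\EE$ and $\Prob$ for uniform averages and probabilities.

\subsection{\it A large sieve inequality}

\begin{lemma}\label{sieve}
Put $D=\exp(z^{1/6})$. Let $\PP_a$ be a non-tiny factor of a good or reduced box, and let $\frac12\exp(z^{1/4})\le\log M\le4\log X$. Consider a list of at most $M$ irreducible Artin representations $\rho$ of $\Gal(\overline\Q/k)$, in which no isomorphism class occurs more than $D$ times. Suppose that each is unramified at $\PP_a$ and has image a $p$-group, dimension at most $D$, and conductor of norm at most $M^D$. Then for any weights $|b_\fl|\le1$,
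$$\sum_\rho\Big|\sum_{\fl\in\PP_a}b_\fl\tr\rho(\Frob_\fl)\Big|\le M\,|\PP_a|\exp\big(-\exp(\tfrac12z^{1/4})\big).$$
\end{lemma}

\begin{proof}
We use the classical device of lengthening the inner sum by raising it to a power. At the cost of a factor $D$, assume that the $\rho$ are distinct. Let $a_\rho$ be the completely multiplicative function on ideals with $a_\rho(\fl)=\tr\rho(\Frob_\fl)$ at unramified primes of norm greater than $4D^4$, and $a_\rho(\fl)=0$ at the other primes. Let $H$ be the upper endpoint of $\PP_a$. Put $r=\lceil D^4(1+\log M/\log H)\rceil$ and $Y=H^r$, and set
$$S(\rho,\rho')=\sum_\fn a_\rho(\fn)\overline{a_{\rho'}(\fn)}\,e^{-\mathrm N\fn/Y}.$$
Rankin's trick gives $S(\rho,\rho)\ll Y\zeta_k(1+1/\log Y)^{2D^2}\le Y(C\log Y)^{2D^2}$.

Let $\rho\ne\rho'$. Then $L(s,\rho\otimes\overline{\rho'})$ is entire, since $p$-groups are monomial. On $\mathrm{Re}\,s\ge3/4$, the Dirichlet series of $a_\rho\overline{a_{\rho'}}$ is this $L$-function times a holomorphic Euler product bounded by $\exp O(D^6+D^3\log M)=M^{O(D^3)}$. Mellin inversion and the convexity bound give $|S(\rho,\rho')|\le Y^{3/4}M^{O(D^3)}\le Y/M$.

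Let $\Sigma$ be the sum to be estimated. Apply H\"older's inequality, expand the $r$th powers of the inner sums, and apply Cauchy--Schwarz over ideals of norm at most $Y$. An ideal is an ordered product of $r$ primes in at most $r!$ ways, so
$$\Sigma^r\ll M^{r-1}\big(r!\,|\PP_a|^r\big)^{1/2}\Big(\sum_{\rho,\rho'}|S(\rho,\rho')|\Big)^{1/2}.$$
Therefore $\Sigma\ll M^{1-1/(2r)}(rH|\PP_a|)^{1/2}\log Y\le M|\PP_a|\,e^{O(z)}M^{-1/(2r)}$. As $(\log M)/r\gg D^{-4}\exp(z^{1/4})$, the lemma follows.
\end{proof}

\section{Equidistribution of Frobenius elements}\label{equi}

\subsection{\it The first digit}
Fix a good box, and choose $b_0$ to be a non-small index of level $0$. Let $R'$ be $R$ if $\theta\ne1$, and $R$ with column $b_0$ deleted if $\theta=1$. The \emph{corner} consists of the entries both of whose indices are small. Results of the following kind go back to Gerth \cite{Gerth}; see also \cite{Smith}, \cite{KP}.

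\begin{prop}\label{redei}
Up to an error $o(1)$ in total variation, the entries of $R'$ outside the corner are uniformly distributed, independent of each other, and independent of the corner.
\end{prop}

\begin{proof}
As $p^{t^2}\varepsilon=o(1)$, it suffices to show that $|\EE\,\zeta^{\sum h_{ab}R_{ab}}|\le\varepsilon$ whenever $(h_{ab})$ is supported on the entries of $R'$ but not on the corner. The exponent is $-\sum_ah_{aa}\xi_{aa}$ plus the sum over pairs $\{a,b\}$ of
$$h_{aa}e_{ab}+h_{bb}e_{ba}-h_{ab}\xi_{ab}-h_{ba}\xi_{ba}.$$
Call a pair \emph{active} if this is a non-trivial combination in the sense of Lemma \ref{recip}. Some active pair contains a non-small index. This is clear if $\theta\neq1$. If $\theta=1$ and it failed, the pairs $\{a,b_0\}$ would give $h_{aa}=0$ for all $a$, and then $h$ would vanish outside the corner.

Suppose that an active pair $\{a,b\}$ has no tiny index. Fix the other coordinates and apply Lemmas \ref{recip} and \ref{sieve}, with the characters indexed by $\PP_b$.

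Otherwise let $a$ be a non-small index in an active pair. All its active partners are tiny, and $h_{aa}\xi_{aa}=0$. As a function of $\fl_a$, the summand is then a constant times a Hecke character of order $p$ that is ramified at a tiny prime. We detect the class modulo $q$ by further characters. The resulting Hecke characters are non-real, and the norms of their conductors are at most $\exp\sqrt{\log H}$, where $H$ is the endpoint of $\PP_a$. By the prime ideal theorem \cite[Ch.~5]{IK}, the sum over $\PP_a$ is $O(H\exp(-c\sqrt{\log H}))$. This is at most $\varepsilon|\PP_a|$.
\end{proof}

\subsection{\it Higher digits}
Now fix a reduced box. For distinct indices $a,b$ and a set $U$ of other indices, let $\mu(a,b;U)\in\F_p$ be the reduction of the coefficient of $\prod_{u\in U}Z_{\fl_u}$ in $\partial_{\fl_b}s_{\fl_a}$. It is a function of the coordinates in $\{a,b\}\cup U$ only.

\begin{prop}\label{higher}
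Let $V=\{a,b\}\sqcup U$ consist of non-tiny indices, with $3\le|V|\le z^{1/10}$. For $u\in V$ let $g_u$ be a function on $\prod_{u'\in V}\PP_{u'}$ that is bounded by $1$ and independent of the coordinate $u$. Then for $i\in\F_p^\times$,
$$\Big|\EE\ \zeta^{i\mu(a,b;U)}\prod_{u\in V}g_u\Big|\le\varepsilon .$$
\end{prop}

\begin{proof}
Put $W=V\setminus\{a\}$ and $h=|W|$. Consider the functions
\begin{equation}\label{lower}
e_{au},\quad e_{bu},\quad \mu(a,b;U')\ \ (U'\subsetneq U),\quad \mu(u,b;U')\ \ (U'\subset U\setminus\{u\}),
\end{equation}
where $u$ runs over $U$. They have at most $\exp(e^{O(h)})$ joint level sets. We estimate the contribution of one such set $\Omega$.

\smallskip
{\it Governing representations.} A \emph{cube} $c$ is a choice of an ordered pair $\fl_u,\fl'_u\in\PP_u$ for each $u\in W$. Call it \emph{admissible} if $\fl_u\ne\fl_u'$ for all $u$, and each function in (\ref{lower}) not involving $a$ is constant on its vertices.

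Let $S=\F_p[\epsilon_u:u\in U]/(\epsilon_u^2)$. Given an admissible $c$, specialise $Z_{\fl_u}\mapsto\epsilon_u$ and $Z_{\fl'_u}\mapsto-\epsilon_u$ for $u\in U$, and all other variables to $0$. Let $\nu(g)$ and $d(g)$ be the images of $\bar g$ and of $\partial_{\fl_b}g-\partial_{\fl_b'}g$. Then $\phi_c=(d,\nu)$ is a homomorphism $\fF\to S\rtimes S^\times$. The coefficient of $\prod_{u\in U'}\epsilon_u$ in $d(s_\fl)$ is the alternating sum of the corresponding coefficients $\mu$ over the face of $c$ indexed by $\{b\}\cup U'$.

We claim that $\phi_c$ factors through $G$. We have $\phi_c(\delta g)=(\theta(\delta)d(g),\nu(g))$ and $\phi_c(x_\fl)^p=1$. So by Lemma \ref{koch} it suffices that $\phi_c(s_\fl)$ commute with $\phi_c(x_\fl)$ for each $\fl\in\PP$. If $\fl$ is not in the cube, then $\phi_c(x_\fl)=1$. If $\fl\in\{\fl_b,\fl_b'\}$, we need $\nu(s_\fl)=1$, which holds because the $e_{bu}$ are constant. If $\fl\in\{\fl_u,\fl'_u\}$ with $u\in U$, we need $\epsilon_ud(s_\fl)=0$, which holds because the $\mu(u,b;U')$ are constant. This proves the claim.

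Let $\iota=(\prod_{u\in U}\epsilon_u,1)$. For any vertex of $c$, the iterated commutator of its $h$ inertia generators, starting with the one of index $b$, maps to $\iota^{\pm1}$. So $\iota$ lies in the image of $\phi_c$, where it is central. Choose an irreducible complex representation $\rho_c$ of this image in which $\iota$ acts by $\zeta^i$. Put $\chi_c(\fl_a)=\tr\rho_c(\Frob_{\fl_a})/\dim\rho_c$.

Suppose that every vertex of $c$, together with $\fl_a$, lies in $\Omega$. Then $\nu(s_a)=1$, and all coefficients of $d(s_a)$ vanish except the top one. So $\phi_c(\sigma_a)=\iota^m$, where $m$ is the alternating sum of $\mu(a,b;U)$ over $c$. Thus
\begin{equation}\label{central}
\zeta^{im}=\chi_c(\fl_a).
\end{equation}

\smallskip
{\it Cauchy--Schwarz.} We use the box inequality, which follows from $h$ applications of Cauchy--Schwarz. Let $f$ be a function of $h$ variables, and let $g_1,\dots,g_h$ be bounded by $1$, with $g_u$ independent of the $u$th variable. Then $|\EE f\prod g_u|^{2^h}$ is at most the mean, over all cubes, of the product of the values of $f$ at the vertices, conjugated at the odd vertices.

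Apply this for each $\fl_a$ to $f=\one_\Omega\,g_a\,\zeta^{i\mu(a,b;U)}$, and average over $\fl_a$. Cubes with a repeated prime have proportion at most $\exp(-\frac12\exp(z^{1/4}))$, and we discard them here and below. By (\ref{central}), the $2^h$th power of the contribution of $\Omega$ is bounded by
$$\EE_{\fl_a}\EE_c\ g(c)\,\chi_c(\fl_a)\prod_{u\in W}g'_u .$$
Here $|g(c)|\le1$, and $g(c)=0$ unless $c$ is admissible. The factors $g'_u$ impose the conditions of $\Omega$ that involve $a$. Each of these conditions omits an index of $W$, so we can arrange that $g'_u$ is independent of the pair $(\fl_u,\fl'_u)$.

Apply the box inequality again, with these $h$ pairs as the variables. We must now bound the mean, over choices of four distinct primes in each $\PP_u$, of
$$\Big|\EE_{\fl_a}\ \frac{\tr\varrho(\Frob_{\fl_a})}{\dim\varrho}\Big| .$$
Here $\varrho$ is a tensor product of $2^h$ representations $\rho_c$ or $\overline{\rho_c}$, and choices leading to an inadmissible $c$ count as zero. By convexity we may replace $\varrho$ by one of its irreducible constituents $\rho$.

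\smallskip
{\it The sieve.} Let $L_0$ be the compositum of $k$ and the fields of the $\psi_\fl$, for the $4h$ chosen primes. Over $L_0$ every $\nu$ is trivial, so $\varrho$ becomes abelian of exponent dividing $p$. Thus $\rho$ is contained in the induction from $L_0$ to $k$ of a character of order dividing $p$, unramified outside $p\prod\ell$. It has dimension at most $p^{4h}$. As $L_0/k$ is unramified at $p$, its conductor has norm at most $(p\prod\ell)^{O(p^{4h})}$.

Each of the $4h$ primes lies in a vertex of one of the $2^h$ cubes. The commutator attached to that vertex acts by a non-trivial scalar in the corresponding $\rho_c$. It acts trivially in the other tensor factors, since each of these kills one of the inertia generators involved. So $\rho$ is ramified above every one of the $4h$ primes, and it arises from at most $24^h$ choices.

Lemma \ref{sieve} now applies with $M=\prod_{u\in W}|\PP_u|^4$. The contribution of $\Omega$ is therefore $O(\exp(-4^{-h}\exp(\frac12z^{1/4})))$. Since $h\le z^{1/10}$, the sum over all $\Omega$ is at most $\varepsilon$.
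\end{proof}

\section{Some random matrix theory}\label{random}

Fix a good box. An index is \emph{free} if it is non-small, of level $0$, and different from $b_0$. There are $\gg z$ free indices.

Let $I_j$ be the set of indices of level at least $j$, and $R_j$ the submatrix of $R$ on $I_j$. Let $P_j$ be the diagonal matrix on $I_j$ with entry $c_a\bmod p$ if $j(a)=j$, and $0$ otherwise. Put $M_j(y)=R_j+yP_j$, with one exception: if $\theta=1$ and $j=0$, we replace column $b_0$ by $-P_0\one$, where $\one$ is the vector of ones. Let $\Phi_j=\det M_j\in\F_p[y]$.

We say that $y_0\in\overline\F_p$ is \emph{critical} for $j$ if $y_0\in\F_p$, or $y_0$ is a multiple root of $\Phi_j$, or $j\ge J$.

\begin{definition}
The matrix $R$ is \emph{typical} if the following hold. In (T2) and (T3), $y_0$ is any critical point for $j$, and $\alpha$, $\beta$ are any non-zero vectors over $\overline\F_p$ with $\alpha M_j(y_0)=0$ and $M_j(y_0)\beta=0$, extended by zero outside $I_j$.
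\begin{itemize}
\item[(T1)] For $j<J$ we have $\Phi_j\ne0$ and $\deg\Phi_j\ge t_j-N$. Every critical $y_0$ satisfies $[\F_p(y_0):\F_p]\ord_{y_0}\Phi_j\le N$.
\item[(T2)] If $j\ge1$, there is a non-small $a$ with $\alpha_a\ne0$, a free $b$ with $(\alpha R)_b=0\ne(R\beta)_b$, and at least $\sqrt z$ free $u$ with $(\alpha R)_u=(R\beta)_u=0$.
\item[(T3)] If $j=0$, there is a free $a$ with $\alpha_a\ne0$, a free $b$ with $\alpha_b=0\ne\beta_b$, and at least $\sqrt z$ free $u$ with $\alpha_u=\beta_u=0$.
\end{itemize}
\end{definition}

\begin{prop}\label{typical}
Uniformly over good boxes, $R$ is typical with probability $1-o(1)$.
\end{prop}

We will need the following lemma.

\begin{lemma}\label{pencil}
Let $P$ be an $r\times r$ matrix over $\F_p$ of rank $n$, let $Q$ be a uniformly random $r\times r$ matrix, and let $1\le h\le n/3$. There is an event of probability $O(p^{-h})$ outside which $\det(Q+yP)$ takes each value with probability at most $p^{h-n-1}$.
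\end{lemma}

\begin{proof}
We may assume that $P=\diag(1_n,0)$. Delete the first row to get a pencil $Q'+yP'$. Let $\beta(y)=\sum_{i=0}^e\beta_iy^i$ be a non-zero kernel vector of least degree. By Kronecker's normal form \cite[Ch.~XII]{Gantmacher}, the $\beta_i$ are linearly independent, and $2e\le n-1$ if the kernel has rank greater than one.

The equations are $P'\beta_e=0$, $Q'\beta_0=0$ and $Q'\beta_i=-P'\beta_{i-1}$. The expected number of independent tuples satisfying them is at most
$$p^{(e+1)r-(n-1)}\,p^{-(e+1)(r-1)}=p^{e+2-n}.$$
So $e\ge n-h$ outside an event of probability $O(p^{-h})$. The kernel then has rank one, and the vector of cofactors of the first row is a non-zero multiple of $\beta(y)$. These cofactors span an $\F_p$-space of dimension $e+1$. As the first row of $Q$ varies, the determinant is uniform on a coset of this space.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typical}]
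By Proposition \ref{redei} we may suppose that the corner is fixed and that the rest of $R'$ is uniform. If $I_j$ contains a small index, then (B2) and (B3) give $\gg z^{2/3}$ non-small indices of level $j+1$.

\smallskip
(T1). Suppose that $I_j$ contains small indices. Add to each small row of $M_j$ a random $\F_p$-combination of the non-small rows of level $j+1$. This changes neither $\Phi_j$, nor the coefficient of $y$, nor the replaced column. It makes the corner uniform and independent of the rest, provided that those rows have full rank on the small columns. So up to an error $\exp(-\sqrt z)$ we may take the corner to be uniform as well.

Then $\Phi_j$ is as in Lemma \ref{pencil} with $n=t_j$. If $\theta=1$ and $j=0$, we first turn the replaced column into a basis vector by row operations and expand along it; this gives $n=t_0-1$.

Among polynomials of degree at most $n$, the proportion that are non-zero and divisible by a given $g^e$ is at most $p^{-e\deg g}$. Sum this over irreducible $g$ and over $e$ with $e\deg g>N$, where $e\ge2$ or $\deg g=1$. The sum is $O(p^{-N/3})$. So the proportion of polynomials violating (T1) is $O(p^{-N/3}+p^{-n})$. Taking $h=\min(N/6,n/3)$, we see that (T1) fails for $j$ with probability $O(p^{-N/6}+p^{-t_j/3})$. As $J\ll N^3$, and by (B2), the sum over $j<J$ is $o(1)$.

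\smallskip
Given (T1), the left and right kernels of $M_j(y_0)$ at a critical point lie in the $\overline\F_p$-spans of $\F_p$-spaces $W^-$ and $W^+$ of dimension at most $N$. For $j<J$ take the traces of the kernel vectors defined over $\F_p(y_0)$. For $j\ge J$ take all of $\F_p^{I_j}$.

Call a family $w_1,\dots,w_r$ of vectors over $\F_p$ \emph{rich} if every element of $\F_p^r$ equals $(w_{1,u},\dots,w_{r,u})$ for at least $\sqrt z$ free indices $u$. If $r\le2N$ then $p^r=z^{o(1)}$. By Chernoff's bound, a uniformly random family then fails to be rich with probability at most $\exp(-z^{2/3})$.

\smallskip
(T2). A left kernel vector supported on small indices gives a dependence among the rows of the block of $R_j$ with small rows and non-small columns. This has probability at most $\exp(-\sqrt z)$.

Next condition on $R_1$, which determines the spaces $W^\pm$ for all $j\geq1$. Take bases $\alpha_i$ of $W^-$ and $\beta_i$ of $W^+$. The free coordinates of the vectors $\alpha_iR$ and $R\beta_i$ are independent and uniform. So with probability $1-o(1)$, this family is rich for each of the $O(z^2)$ pairs $W^\pm$. This gives (T2).

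\smallskip
(T3). If $\theta=1$, drop the coordinate $b_0$ from the vectors of $W^+$. A non-zero kernel vector stays non-zero, since $P_0\one\ne0$. Let $P'$ consist of the columns of $P_0$ that correspond to those of $R'$. Taking traces in the kernel equations gives
\begin{equation}\label{incl}
R'W^+\subset P'W^++\F_pP_0\one,\qquad W^-R'\subset W^-P' .
\end{equation}
Fix bases of two spaces of dimensions $r,r'\le N$. For uniform $R'$, these spaces satisfy (\ref{incl}) with probability at most $p^{-t(r+r')+O(N^2)}$. Fixing the corner multiplies this by at most $\exp O(\sqrt z)$. At most $p^{t(r+r')}\exp(-z^{2/3})$ pairs of bases fail to form a rich family. So with probability $1-o(1)$, every pair satisfying (\ref{incl}) is rich. This gives (T3).
\end{proof}

\section{Roots of Iwasawa polynomials}\label{roots}

In this section $\psi$ lies in a fixed reduced box and has typical R\'edei matrix. A root $\kappa$ of $f_{\theta\psi}$ is \emph{bad} if it is multiple or if $1+\kappa\in\mu_p(1+p\Z_p)$.

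For $v(\kappa)>0$, let $j=j(\kappa)\ge0$ be least with $p^jv(\kappa)\ge1$, and let $y(\kappa)\in\overline\F_p$ be the residue of $\kappa^{p^j}/\pi$. Put $B=\tilde A$ if $\theta=1$ and $j=0$, and $B=A$ otherwise. Put $f=\det B$. By Proposition \ref{det} and (\ref{tilde}), $\kappa$ has the same multiplicity in $f$ as in $f_{\theta\psi}$.

\begin{lemma}\label{kernel}
Let $\beta$ be a primitive vector with $v(B(\kappa)\beta)>1$. Then its reduction $\bar\beta$ is supported on $I_j$ and is killed by $M_j(y(\kappa))$. If $j\ge1$ and $b$ has level $0$, then $c_b\kappa\beta_b/\pi$ is integral with residue $-(R\bar\beta)_b$. The same statements hold for row vectors.
\end{lemma}

\begin{proof}
We use (\ref{firstorder}). For $a\notin I_j$, the diagonal entry of row $a$ has valuation $d_av(\kappa)<1$, while the other entries are divisible by $\pi$. So $\bar\beta_a=0$. The other assertions follow on dividing the relevant rows by $\pi$ and reducing. For $\tilde A$, note that $A_0/\pi\equiv-P_0\one$ modulo $\fm$.
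\end{proof}

\subsection{\it Clusters of roots}
Let $\D(\kappa,\varrho)$ be the disc $v(T-\kappa)\ge\varrho$. Let $v_\D(f)$ be the least valuation of $f$ on a disc $\D$. As a function of $\varrho$, the slope of $v_{\D(\kappa,\varrho)}(f)$ is the number of roots of $f$ in the disc. Put $E(r)=\sum_a\min(1,d_ar)$.

\begin{lemma}\label{cluster}
Let $\kappa$ be a bad root and $r=\min(1,v(\kappa))$. Then $y(\kappa)$ is critical for $j(\kappa)$. The series $f$ has $O(N)$ roots in $\D(\kappa,2)$, and
$$v_{\D(\kappa,\varrho)}(f)\le E(r)+O\big(N(\varrho+\log z)\big)\qquad(\varrho\ge2).$$
\end{lemma}

\begin{proof}
Write $y_0=y(\kappa)$. Suppose first that $j=0$. Then $f(\pi y)/\pi^t$ reduces to $\Phi_0$. So $v_{\D(\kappa,1)}(f)=t=E(1)$, and exactly $\ord_{y_0}\Phi_0$ roots $\kappa'$ satisfy $v(\kappa'-\kappa)>1$. Either $\kappa$ is multiple or $\kappa\in\Oc$, so $y_0$ is critical. The lemma follows from (T1).

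Now let $j\ge1$. Then $\kappa$ is multiple, $r=v(\kappa)$ and $f=\det A$. Put $w(r)=v_{\D(0,r)}(f)$ and $\lambda_i=\sum_{a\notin I_i}d_a$. Let $\Phi_i^*=\det(R_i+yP_i)$. This equals $\Phi_i$, except that $\Phi^*_0=-y\Phi_0$ when $\theta=1$. For $i<J$, (\ref{firstorder}) shows that on the circle $v(T)=p^{-i}$ the dominant part of $f$ is
$$\pi^{|I_i|}\,\Phi^*_i(T^{p^i}/\pi)\prod_{a\notin I_i}c_aT^{d_a}.$$
Hence $w(p^{-i})=E(p^{-i})$. Moreover $f$ has $\lambda_i+p^i\ord_0\Phi_i^*$ roots of valuation $>p^{-i}$, and $\lambda_i+p^i\deg\Phi^*_i$ roots of valuation $\ge p^{-i}$. For $y'\neq0$, it has $p^i\ord_{y'}\Phi^*_i$ roots $\kappa'$ on the circle with $y(\kappa')=y'$.

Let $n_*$ be the number of roots having a $K$-conjugate in the open disc $v(T-\kappa)>r$. We claim that $y_0$ is critical and that
\begin{equation}\label{mass}
r\,n_*=O(N),\qquad w(r)\le E(r)+O(N).
\end{equation}
There are three cases.

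-- Suppose that $j<J$ and $r=p^{-j}$. Put $e=[\F_p(y_0):\F_p]$, so that $n_*=p^je\ord_{y_0}\Phi_j$. The field $K(\kappa)$ has ramification index at least $p^j$ and residue degree at least $e$ over $K$. All conjugates of $\kappa$ are multiple roots, so $n_*\ge2p^je$. Thus $y_0$ is critical, and (T1) gives (\ref{mass}).

-- Suppose that $j<J$ and $p^{-j}<r<p^{1-j}$. Then $y_0=0$ is critical. By (T1) this open annulus contains at most $2p^jN$ roots. The function $w-E$ vanishes at $p^{-j}$, and has slope at most $p^jN$ on the interval. This gives (\ref{mass}).

-- Suppose that $j\ge J$. Then $y_0$ is critical by definition. From the value of $w(p^{1-J})$, the valuations of the roots of valuation $<p^{1-J}$ sum to $|I_{J-1}|-\deg\Phi^*_{J-1}\le2N$. There are at most $\lambda_J$ other roots. So $rn_*\le 2N$, and $w(r)\le r\lambda_J+2N\le E(r)+2N$.

For $h>0$ let $n(h)$ be the number of roots in $\D(\kappa,r+h)$. Let $K'$ be the fixed field of the stabiliser of this disc in $\Gal(\overline K/K)$. The conjugate discs are disjoint, so $[K':K]\,n(h)\le n_*$.

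We have $v((1+x)^p-1)\ge\min(pv(x),v(x)+p-1)$. So there is a power $Q\le p^2\max(1,1/h)$ of $p$ with $v(g\kappa^Q/\kappa^Q-1)\ge2$ for all $g\in\Gal(\overline K/K')$. Ax's theorem \cite{Ax} states that if $v(gx-x)\ge c$ for all such $g$, then $v(x-x')\ge c-v(p)p/(p-1)^2$ for some $x'\in K'$. The loss here is less than $2$. So $K'$ contains an element of valuation $Qr$, and $[K':K]\,Qr\ge1$. With (\ref{mass}) this gives
$$n(h)\ll N\max(1,1/h).$$
In particular $\D(\kappa,2)$ contains $O(N)$ roots. Also $n(h)\le\lambda\le z^4$. We conclude from the formula $v_{\D(\kappa,\varrho)}(f)=w(r)+\int_0^{\varrho-r}n(h)\,dh$.
\end{proof}

\subsection{\it Linearisation}
Put $L=\lfloor\log z\rfloor$. We call a bad root $\kappa$ \emph{$m$-tight} if the interval $[m/L,2m]$ contains no $v(\kappa'-\kappa)$ with $\kappa'$ a root of $f$, and no valuation of an elementary divisor of $B(\kappa)$.

By Lemma \ref{cluster}, only $O(N)$ numbers of the first kind are at least $2$. By Lemma \ref{kernel} and the criticality of $y(\kappa)$, at most $N$ of the second kind are. For $m=L^{2i}$ the intervals are disjoint. So every bad root is $m$-tight for some $m$ in
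$$\mathcal M=\{L^{2i}:1\le i\le CN\}.$$
Each such $m$ satisfies $L^2\le m\le z^{o(1)}$.

Let $\fa_n=(\pi^n,T^{n\lambda})\subset\Lambda$. Its elements have valuation at least $n$ wherever $v(T)\ge1/\lambda$. An \emph{$n$-cell} is a level set, in the reduced box, of the map $\psi\mapsto(A,A_0)\bmod\fa_n$. For $n\ge2$, the matrix $R$ is constant on each $n$-cell.

\begin{prop}\label{linear}
Let $m\in\mathcal M$, and let $\CC$ be an $m$-cell with typical $R$. The characters of $\CC$ having an $m$-tight bad root are covered by at most $2\lambda$ sets of the form
\begin{equation}\label{set}
\{\psi\in\CC:\ \alpha B_\psi(\kappa_0)\beta\in\HH\},\qquad \HH=\Q_p\,x_*+\{x\in\overline K:v(x)\ge3m/2\}.
\end{equation}
Here $x_*\in\overline K$, the number $\kappa_0$ is a bad root for some $\psi_0\in\CC$, and $\alpha,\beta$ are primitive left and right null vectors of $B_{\psi_0}(\kappa_0)$.
\end{prop}

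\begin{proof}
Let $\kappa$ be an $m$-tight bad root for $\psi\in\CC$. Put $\D=\D(\kappa,m/L)$ and $r=\min(1,v(\kappa))$. On $\D$, row $a$ of $B$ has valuation at least $\min(1,d_ar)$. So for any $\psi_1\in\CC$, with determinant $f_1$, Lemma \ref{cluster} gives
$$v_\D(f_1-f)\ge E(r)+m-1\ge v_\D(f)+0.95\,m .$$
Rescale $\D$ to the unit disc and apply Weierstrass preparation. The monic factors of $f$ and $f_1$ have the same degree. One divides the other modulo elements of valuation $0.95m$, so they are congruent to that precision. Thus $f$ and $f_1$ have the same number $n$ of roots in $\D$, with $1\le n\ll N$, and the two sums of roots differ by an element of valuation at least $0.95m$.

Taking $\psi_1$ fixed, we see that at most $\lambda$ discs $\D$ occur. Sort the pairs $(\psi,\kappa)$ into at most $2\lambda$ classes, according to $\D$ and to whether $\kappa$ is multiple. Fix one pair $(\psi_0,\kappa_0)$ in a class, and write $B_0=B_{\psi_0}$. Choose primitive null vectors $\alpha,\beta$ of $B_0(\kappa_0)$, and put
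$$x_*=(1+\kappa_0)\,\alpha B_0'(\kappa_0)\beta,$$
where the prime denotes $d/dT$. If $\kappa_0$ is multiple we arrange that $x_*=0$. In corank one this is automatic, because $\alpha B'_0(\kappa_0)\beta$ is a non-zero multiple of $(\det B_0)'(\kappa_0)$. In higher corank it is one linear condition on $\beta$.

Let $(\psi,\kappa)$ be in the same class. By tightness, the two sums of roots in $\D$ are $n\kappa$ and $n\kappa_0$, up to terms of valuation greater than $2m$. So $v(\kappa-\kappa_0)\ge0.9m$. Hence $B(\kappa)-B_0(\kappa_0)$ has valuation at least $0.9m$, and so do $\alpha B(\kappa)$ and $B(\kappa)\beta$.

Put $B(\kappa)$ in Smith form, with diagonal entries $\delta_i$. In the new coordinates, $\alpha B(\kappa)\beta=\sum\alpha_i\delta_i\beta_i$. A term with $v(\delta_i)>2m$ has valuation greater than $2m$. A term with $v(\delta_i)<m/L$ equals $(\alpha_i\delta_i)(\delta_i\beta_i)/\delta_i$, and has valuation at least $1.8m-m/L$. Therefore $v(\alpha B(\kappa)\beta)\ge3m/2$.

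Expand $B$ around $\kappa_0$. Since $v(B'(\kappa_0)-B'_0(\kappa_0))\ge m-1$, we get
$$v\Big(\alpha B(\kappa_0)\beta+\frac{\kappa-\kappa_0}{1+\kappa_0}\,x_*\Big)\ge3m/2 .$$
If $\kappa_0$ is multiple we are done. Otherwise $(1+\kappa)/(1+\kappa_0)$ lies in $\mu_p(1+p\Z_p)$ and is congruent to $1$ modulo $\pi^2$. It therefore lies in $\Z_p$, and again $\alpha B(\kappa_0)\beta\in\HH$.
\end{proof}

\section{Proofs of the theorems}\label{proofs}

\subsection{\it Simplicity of zeros}

\begin{prop}\label{rare}
A set of the form (\ref{set}) has probability at most $p^{-m/6}\,\Prob(\CC)+2\varepsilon\exp(z^7)$ in the reduced box.
\end{prop}

\begin{proof}
We first isolate one entry of $B$. Apply (T2) or (T3) to $\bar\alpha$ and $\bar\beta$, as we may by Lemmas \ref{kernel} and \ref{cluster}. We obtain non-small indices $a,b$ and a set $U_0$ of at least $\sqrt z$ further free indices. We claim that
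\begin{equation}\label{isolate}
w:=v(\alpha_a\beta_b)<1,\qquad v(\alpha_{a'}\beta_{b'})>w
\end{equation}
for every other ordered pair $(a',b')$ of distinct elements of $\{a,b\}\cup U_0$.

If $j(\kappa_0)=0$, this is clear from (T3), with $w=0$. If $j(\kappa_0)\ge1$, then (T2) and Lemma \ref{kernel} give $v(\alpha_a)=0$ and $v(\beta_b)=1-v(\kappa_0)$. They also show that $\alpha_b$, and $\alpha_u,\beta_u$ for $u\in U_0$, have valuation greater than $1-v(\kappa_0)$. The claim follows.

Put $\Theta(\psi)=\alpha B_\psi(\kappa_0)\beta$. For $n\ge m$, let $\mathcal E_n$ be the union of the $n$-cells that meet the set (\ref{set}). The sets $\mathcal E_n$ decrease, lie in $\CC$, and contain (\ref{set}). On $\mathcal E_n$ we have $\Theta\in\HH+\{v\ge n\}$.

Call an integer $n\in[m,1.4m]$ \emph{usable} if $\HH$ has no element of valuation $n+w$. The valuations below $3m/2$ that occur in $\HH$ lie in one class modulo $p-1$. So at least $m/6$ integers are usable. It suffices to prove that for each of them
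\begin{equation}\label{step}
\Prob(\mathcal E_{n+1})\le p^{-1}\Prob(\mathcal E_n)+\varepsilon\exp(z^7).
\end{equation}

The element $-\pi^n\alpha_a\beta_b$ has order $p$ in the discrete group $\overline K/(\HH+\{v>n+w\})$. Choose a character $\eta$ of this group that sends it to $\zeta$. Then $\eta(\Theta)^p=1$ on $\mathcal E_n$, and $\eta(\Theta)=1$ on $\mathcal E_{n+1}$. There are at most $p^{t(t+1)n^2\lambda}\le\exp(z^7)$ $n$-cells. So (\ref{step}) will follow if every $n$-cell $\CC'\subset\CC$ satisfies
\begin{equation}\label{cancel}
|\EE\ \one_{\CC'}\,\eta(\Theta)^i|\le\varepsilon\qquad(1\le i\le p-1).
\end{equation}

Let $R^0$ be the value of $R$ on $\CC$. In (\ref{sbar}) replace $R_{aa}$ by $R^0_{aa}$, for every index $a$. This changes nothing where $R=R^0$, and it makes each $\bar s_a$ a function of one coordinate.

Next expand the remaining terms $\pi\,\partial_{b'}s_{a'}$ of (\ref{defA}) in monomials. A monomial of degree $e$ in the variables $Z_{\fl_1},\dots,Z_{\fl_t}$ contributes a multiple of $\pi^{e+1}$. Its coefficient depends on at most $e+2$ coordinates, and on at most $e+1$ if $b'=0$. So modulo $\fa_n$, the modified pair $(A,A_0)$ is a sum of functions of at most $n$ coordinates each. The same is true of $R$. By Fourier inversion, $\one_{\CC'}$ is an average of products of functions bounded by $1$, each depending on at most $n$ coordinates.

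Choose $U\subset U_0$ with $|U|=n-1$. Put $V=\{a,b\}\cup U$, and fix the coordinates outside $V$. In $\eta(\Theta)$ only monomials with $e\le n-1$ matter. Such a term can involve all $n+1$ coordinates of $V$ only if $a',b'$ are distinct elements of $V$ and the monomial is $T^h\prod_{u\in V\setminus\{a',b'\}}Z_{\fl_u}$ for some $h\ge0$. Its contribution to $\Theta$ then lies in $\Z_p\,\pi^n\kappa_0^h\alpha_{a'}\beta_{b'}$. By (\ref{isolate}), $\eta$ kills this unless $(a',b')=(a,b)$ and $h=0$.

Thus $\eta(\Theta)$ is $\zeta^{\mu(a,b;U)}$ times a product of functions that each omit a coordinate of $V$. As $|V|=z^{o(1)}$, Proposition \ref{higher} gives (\ref{cancel}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{boxes} and Proposition \ref{typical}, it suffices to bound, in each reduced box, the probability that $R$ is typical and that there is a bad root. We sum over $m\in\mathcal M$, over the at most $\exp(z^7)$ $m$-cells, and over the sets of Proposition \ref{linear}. By Proposition \ref{rare}, the probability is at most
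$$\sum_{m\in\mathcal M}2\lambda\big(p^{-m/6}+2\varepsilon\exp(2z^7)\big).$$
This is $o(1)$, because $\lambda\le z^4$ and $m\ge\lfloor\log z\rfloor^2$.
\end{proof}

\subsection{\it Relation to the two conjectures}

\begin{proof}[Proof of Theorem \ref{fields}]
Exclude the field of conductor $p^2$. A non-trivial character of $F$ is then the product of a tame $\psi$ of order $p$ and a character of $\Gamma$ of order dividing $p$. Each $\psi$ arises from at most $p$ fields, and their conductors are multiples of that of $\psi$. So for almost all $F$, Theorem \ref{main} applies to $\theta\psi^c$ for all even powers $\theta$ of $\omega$ and all $c\in\F_p^\times$.

Let $F_\psi$ be the field of $\psi$, so that $E(\mu_{p^\infty})=F_\psi(\mu_{p^\infty})$. Let $Y_\infty$ be the Galois group of the maximal abelian $p$-extension, unramified outside $p$, of the real subfield of this field. The space $Y_\infty\otimes K$ is the sum of its $\theta\psi^c$-parts. Those with $c=0$ vanish because $p$ is regular. On the others, $\gamma-1$ has the squarefree characteristic polynomial $f_{\theta\psi^c}$.

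We may take $\gamma_E=\gamma\delta$ with $\delta\in\Gal(F_\psi/\Q)$. Then $\gamma_E$ acts semisimply on $Y_\infty\otimes\Q_p$. Its eigenvalues have the form $\zeta^i(1+\kappa)$, and by Theorem \ref{main} none of these lies in $\Q_p$.

The plus part of $\X_\infty$ is a quotient of $Y_\infty$. The Iwasawa pairing identifies $\X_\infty^-\otimes\Q_p$ with $\mathrm{Hom}(Y_\infty,\Q_p(1))$ \cite[\S3]{KW}. Both properties therefore pass to $\X_\infty\otimes\Q_p$. In particular no $\chi(\gamma_E)^{1-m}$ is an eigenvalue, which gives Conjecture \ref{sch} for $E$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax.
\newblock Zeros of polynomials over local fields: the Galois action.
\newblock J. Algebra 15 (1970), 417--428.

\bibitem{CL} J. Coates, S. Lichtenbaum.
\newblock On $l$-adic zeta functions.
\newblock Ann. of Math. 98 (1973), 498--550.

\bibitem{EJV} J. Ellenberg, S. Jain, A. Venkatesh.
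\newblock Modeling $\lambda$-invariants by $p$-adic random matrices.
\newblock Comm. Pure Appl. Math. 64 (2011), 1243--1262.

\bibitem{Gantmacher} F. R. Gantmacher.
\newblock The Theory of Matrices, vol.~2.
\newblock Chelsea.

\bibitem{Gerth} F. Gerth III.
\newblock Densities for certain $\ell$-ranks in cyclic fields of degree $\ell^n$.
\newblock Compositio Math. 60 (1986), 295--322.

\bibitem{Greenberg} R. Greenberg.
\newblock On a certain $l$-adic representation.
\newblock Invent. Math. 21 (1973), 117--124.

\bibitem{HR} H. Halberstam, H.-E. Richert.
\newblock On a result of R. R. Hall.
\newblock J. Number Theory 11 (1979), 76--89.

\bibitem{IK} H. Iwaniec, E. Kowalski.
\newblock Analytic Number Theory.
\newblock American Mathematical Society.

\bibitem{JS} J.-F. Jaulent, J. Sands.
\newblock Sur quelques modules d'Iwasawa semi-simples.
\newblock Compositio Math. 99 (1995), 325--341.

\bibitem{KW} C. Khare, J.-P. Wintenberger.
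\newblock Ramification in Iwasawa modules.
\newblock arXiv:1011.6393.

\bibitem{Kisilevsky} H. Kisilevsky.
\newblock Some non-semi-simple Iwasawa modules.
\newblock Compositio Math. 49 (1983), 399--404.

\bibitem{KSV} H. Knospe, J. Shen, R. Van Peski.
\newblock Refined random matrix conjectures for zeros of $p$-adic $L$-functions.
\newblock arXiv:2611.17706.

\bibitem{Koch} H. Koch.
\newblock Galois Theory of $p$-Extensions.
\newblock Springer-Verlag.

\bibitem{KP} P. Koymans, C. Pagano.
\newblock On the distribution of $\mathrm{Cl}(K)[l^\infty]$ for degree $l$ cyclic fields.
\newblock arXiv:1812.06884.

\bibitem{Mizusawa} Y. Mizusawa.
\newblock On pro-$p$ link groups of number fields.
\newblock Trans. Amer. Math. Soc. 372 (2019), 7225--7254.

\bibitem{Morishita} M. Morishita.
\newblock Knots and Primes.
\newblock Springer-Verlag.

\bibitem{NSW} J. Neukirch, A. Schmidt, K. Wingberg.
\newblock Cohomology of Number Fields (2nd edition).
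\newblock Springer-Verlag.

\bibitem{OpenAI} OpenAI.
\newblock The conjectures of Leopoldt and Gross--Kuz'min.
\newblock Preprint, December 2026.

\bibitem{Pomerance} C. Pomerance.
\newblock On the distribution of amicable numbers.
\newblock J. Reine Angew. Math. 293/294 (1977), 217--222.

\bibitem{Schneider} P. Schneider.
\newblock \"Uber gewisse Galoiscohomologiegruppen.
\newblock Math. Z. 168 (1979), 181--205.

\bibitem{Sharifi} R. Sharifi.
\newblock The reciprocity conjecture of Khare and Wintenberger.
\newblock Int. Math. Res. Not. (2014), 1409--1424.

\bibitem{Smith} A. Smith.
\newblock $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture.
\newblock arXiv:1702.02325.

\bibitem{Wiles} A. Wiles.
\newblock The Iwasawa conjecture for totally real fields.
\newblock Ann. of Math. 131 (1990), 493--540.

\end{thebibliography}

\end{document}
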